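# Fluctuation-Induced First Order Transitions for Three-Dimensional Gauge–Higgs Models in Singular Limits

Claude

*Autonomous unpublished manuscript*

**Abstract.** A first order phase transition is established for three-dimensional lattice gauge–Higgs models with gauge group $U(N)$ or $SU(N)$, when the scalar self-coupling is small compared with the squared gauge coupling. The result is uniform in the lattice spacing, and the jump of the scalar density is identified to leading order. In particular, this proves the prediction of Halperin, Lubensky and Ma for the compact lattice Ginzburg–Landau model, and its analogue for the $SU(2)$ model of the electroweak transition. The proof combines higher order small noise expansions, localization in the supremum norm, and reflection positivity.

**MSC 2020:** 82B26, 81T25, 82B28, 60H10.

## 1 Introduction

Gauge fields coupled to a scalar order parameter describe superconductors and, after dimensional reduction, the electroweak theory at high temperature. Let $G=U(N)$, $N\ge1$, or $G=SU(N)$, $N\geq2$, with Lie algebra $\mathfrak g$. On the torus $(\mathbb Z/L\mathbb Z)^3$ we attach $U_e\in G$ to links and $\varphi_x\in\mathbb C^N$ to sites, and consider the action
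$$
S=\frac1{2g^2}\sum_{\square}|U_\square-1|^2+\sum_{e=(x,y)}|U_e\varphi_y-\varphi_x|^2+\sum_x\big(r|\varphi_x|^2+\lambda|\varphi_x|^4\big).\tag{1.1}
$$
Here $U_\square$ is the holonomy of a plaquette and $|\cdot|$ is the Hilbert–Schmidt norm. Let $Z_L$ be the integral of $e^{-S}$ against Haar and Lebesgue measure, and $\mathbb P_L$ the corresponding probability measure. Set $f_L=L^{-3}\log Z_L$, and let $f(r)$ be its limit along powers of two. The pressure $f$ is convex, and $-f'(r)$ is the mean density of $|\varphi|^2$.

Mean field theory predicts a continuous transition in $r$. In 1974, Halperin, Lubensky and Ma [HLM] argued that gauge fluctuations make it discontinuous if
$$\kappa:=\lambda/g^2$$
is small. Fix a unit vector $v\in\mathbb C^N$, let $\beta_i$ be the eigenvalues of the form $X\mapsto|Xv|^2$ on $\mathfrak g$, and set
$$c_G=\frac1{6\pi}\sum_i(2\beta_i)^{3/2}.$$
Integrating out the gauge field in a constant background suggests the potential
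$$\tilde r|\varphi|^2-c_Gg^3|\varphi|^3+\lambda|\varphi|^4,$$
with a shifted mass $\tilde r$. For one value of $\tilde r$ it has equal minima at $0$ and at $|\varphi|=c_Gg^3/2\lambda$. We prove that this picture is correct.

**Theorem 1.1.** *For every $\gamma>0$ there is $\kappa_0=\kappa_0(\gamma,G)>0$ such that, whenever*
$$g^3\le\lambda\le\kappa_0g^2,$$
*there is $r_c\in\mathbb R$ with*
$$\Big|f'(r_c+)-f'(r_c-)-\frac{c_G^2g^6}{4\lambda^2}\Big|\le\gamma\,\frac{c_G^2g^6}{4\lambda^2}.$$

For lattice spacing $\mathfrak a$ and continuum couplings $g_*,\lambda_*$, one has $g^2=\mathfrak ag_*^2$ and $\lambda=\mathfrak a\lambda_*$. The hypothesis then reads $\lambda_*/g_*^2\le\kappa_0$ and $\mathfrak a\le\lambda_*^2/g_*^6$. Thus the theorem holds for all sufficiently fine lattices, and the jump in physical units stays of order one as $\mathfrak a\to0$. We do not construct the continuum measure, and we do not treat large $\kappa$.

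The first difficulty is that the barrier between the two minima is of order $g^6\kappa^{-3}$ per site. This is far below the ultraviolet contributions to the pressure, so a Gaussian approximation on the original lattice is useless. The second difficulty is that Lie algebra coordinates and block averages are singular on large fields.

Both are addressed with a block renormalization. One expands to a fixed high order in a joint scaling regime, with explicit control of the divergence of the coefficients, as Gess, Wu and Zhang [GWZ] do for stochastic heat equations. Following [GWZ], one also cuts off the singular nonlinearity, and shows by a supremum estimate that the cutoff is rarely felt. We apply this to the fluctuations on one length scale at a time. No estimate from [GWZ] is needed.

A third difficulty is that the effective actions are not reflection positive. We therefore use them only on small tori, and transfer the resulting bounds to infinite volume within the original model.

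### 1.1 Applications

For $G=U(1)$, (1.1) is the compact lattice Ginzburg–Landau model, and small $\kappa$ corresponds to strongly type I superconductors. For $G=SU(2)$, it is the effective theory of the electroweak transition, and small $\kappa$ corresponds to a light Higgs boson. Section 9 gives the constants.

### 1.2 Comments on the literature

The mechanism goes back to Coleman and Weinberg [CW], to [HLM], and to Kirzhnits and Linde [KL]. Simulations find a first order transition at small $\kappa$, and not at large $\kappa$ [KLRS, KKLP].

Rigorous work on the phase diagram includes the analyticity region of Osterwalder and Seiler [OS] and the order parameter of Kennedy and King [KK]; see the review [BN]. Van Enter and Shlosman [vES] proved first order transitions for gauge models with sharply peaked interactions. Ultraviolet problems were treated by Bałaban [Ba1, Ba3] and King [Ki], and in two dimensions recently in [BCHZ]. Chatterjee [Ch] and Brennecke [Br] computed the leading term of the pure gauge free energy. We know of no earlier proof of a first order transition for (1.1) at weak coupling.

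Several tools are borrowed.

- The block averages and constrained minimizers follow Bałaban [Ba2, Ba3].
- Fixing relevant couplings at the final scale follows Polchinski [Po].
- Expansion by repeated integration by parts appears in [BFLLS].
- Chessboard estimates [FILS, Bi] were applied to first order transitions in [KS], and combined with Gaussian free energies in [BCK].
- The comparison of axial gauge and periodic determinants is as in [Br].

### 1.3 Structure of the paper

Section 2 introduces the scales and the block map, and Section 3 treats the linearized problem. Section 4 constructs the expansion coefficients and Section 5 bounds the remainder. Large fields are excluded in Section 6. The effective potential is computed in Section 7, and Theorem 1.1 is proved in Section 8. Section 9 contains examples.

## 2 Preliminaries

### 2.1 Notations

The lengths $L,\ell,b,D$ are powers of two. Put $\chi=g\varphi$, $u=(U,\chi)$ and $D_e\chi=U_e\chi_y-\chi_x$. Up to a constant factor in $Z_L$, the weight is $\exp(-\mathcal S/g^2)$, where
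$$\mathcal S=\mathcal E(u)+\sum_x(r|\chi_x|^2+\kappa|\chi_x|^4),\qquad \mathcal E(u)=\tfrac12\sum_\square|U_\square-1|^2+\sum_e|D_e\chi|^2 .$$
Let $\|u\|$ be the largest of the numbers $|U_\square-1|$ and $|\chi_x|$. We write $Z_L(\mathcal A)$ for the integral restricted to an event $\mathcal A$.

*Invariant* means invariant under complex conjugation and under $(U,\chi)\mapsto(\Omega U\Omega^{-1},\Omega\chi)$ for constant $\Omega\in U(N)$. All our constructions commute with these maps. An invariant polynomial has no linear term and is even in the scalar variables. Its terms bilinear in scalar variables are multiples of the real inner product $\langle\cdot,\cdot\rangle$.

Let $\Gamma_{x,y}$ be the path from $x$ to $y$ that changes the coordinates in increasing order. The *axial variables* at $x$ are $\chi_x$ and
$$a^x_e=\log\big(U(\Gamma_{x,y})U_eU(\Gamma_{x,y'})^{-1}\big),\quad e=(y,y'),\qquad w^x_y=U(\Gamma_{x,y})\chi_y-\chi_x .$$
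A gauge transformation rotates them all by its value at $x$. The size of $a^x_e$ is at most $C|y-x|\max|U_\square-1|$, and that of $w^x_y$ is at most $C|y-x|\max|D_e\chi|$.

### 2.2 The scaling regime

We fix, in this order, a large $b$, a small $\sigma>0$, the order $n=\lceil60+5/\sigma\rceil$, a small $\alpha>0$, and finally $\kappa_0$. Set
$$\varepsilon_k=g^2b^k,\qquad h_k=\varepsilon_k/\kappa,\qquad\delta_k=h_k^{1/5},\qquad R_k=\lceil h_k^{-\alpha}\rceil .$$
These are the noise intensity, the ratio of $b^k$ to the expected penetration depth, the field cutoff, and the interaction range on level $k$. Since $h_0\le\kappa$, there is $K\geq 0$ with $\kappa^\sigma/b<h_K\le\kappa^\sigma$. For $k\le K$,
$$h_k^{1+1/\sigma}\le\varepsilon_k\le h_k,\qquad K-k\le C\log(1/h_k).\tag{2.1}$$
We write $r=r_*+t$, with $r_*$ chosen in Theorem 4.2, and put $\tau_k=b^{2k}t$. We assume that $m:=\tau_K/\varepsilon_K$ satisfies $|m|\le C_0$, with $C_0$ fixed in Section 7. Then $|\tau_k|\le C_0\varepsilon_k$.

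Constants never depend on $g,\lambda,k,K$ or $L$. The exponents in the finitely many bounds of the form $R_k^C$ do not depend on $\alpha$. We choose $\alpha$ so that all these bounds are at most $h_k^{-1/100}$. The symbol $O(h^\infty)$ means $O(h^q)$ for every $q$, and $o(1)$ tends to zero with $\kappa_0$, uniformly in $g$.

### 2.3 Reflection positivity

The measure $\mathbb P_L$ is reflection positive for planes through sites, since the two halves are conditionally independent mirror images. Tile the torus by closed cubes $B$ of side $\ell\le L/2$, and let $\theta_B$ be the product of reflections taking $[0,\ell]^3$ to $B$. For a function $\mathsf F\ge0$ of the variables in $[0,\ell]^3$, put
$$\mathfrak z_L(\mathsf F)=\Big(\mathbb E_L\prod_B\theta_B\mathsf F\Big)^{(\ell/L)^3}.$$
The chessboard estimate ([FILS], [Bi, Theorem 5.8]) states that $\mathbb E_L\prod_B\theta_B\mathsf F_B\le\prod_B\mathfrak z_L(\mathsf F_B)$.

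**Lemma 2.1.** *The sequence $f_L$ is nonincreasing, and*
$$\mathfrak z_L(\mathsf F)\le\mathfrak z_{2\ell}(\mathsf F)\exp\big(\ell^3(f_{2\ell}-f)\big).$$

*Proof.* A slab of thickness $\ell$, with the reflected functions inserted, defines a Hilbert–Schmidt kernel $T$ between the configurations on its two faces. Here the weights within a face are shared equally by the adjacent slabs. The reflected slab defines $T^*$. So the unnormalized integral equals
$$\operatorname{tr}(TT^*)^{L/2\ell}\le(\operatorname{tr}TT^*)^{L/2\ell}.$$
Doing this in each direction bounds it by the $(L/2\ell)^3$-th power of the integral on the torus of side $2\ell$. The case $\mathsf F=1$ gives monotonicity. Dividing by $Z_L\ge e^{L^3f}$ gives the second claim. ∎

### 2.4 The block map

Let $B_y=by+\{0,\dots,b-1\}^3$. Apply the gauge transformation that equals $1$ at the points $by$ and makes $U=1$ on the paths $\Gamma_{by,x}$, $x\in B_y$. In this gauge, define the following variables.

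- For a coarse link $c=(y,y+\hat\mu)$, let $\bar U_c$ be the variable of the link from $B_y$ to $B_{y+\hat\mu}$ on the line through $by$.
- For the other links between these two blocks, put $Z_e=\log(U_e\bar U_c^{-1})$.
- For non-tree links inside a block, put $Z_e=\log U_e$. On all remaining links put $Z_e=0$.

The logarithm is set to zero outside a fixed invariant neighbourhood of $1$.

Sum $b^{-3}Z_e$ over the links of the segments $[x,x+b\hat\mu]$, $x\in B_y$. Let $Z_c^-$ and $Z_c^+$ be the parts of this sum from links starting in $B_y$ and in $B_{y+\hat\mu}$. The block field $u'=(U',\chi')$ is
$$U'_c=e^{Z_c^-}\bar U_ce^{Z_c^+},\qquad\chi'_y=b^{-2}\sum_{x\in B_y}\chi_x .$$
This map is gauge covariant. Let $Z$ collect the free $Z_e$ and orthonormal coordinates of the mean-zero vectors $(\chi_x-\chi'_y/b)_{x\in B_y}$.

For fixed $Z$, the map $\bar U\mapsto U'$ preserves Haar measure. Hence, for gauge invariant integrands supported on small fields,
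$$du=\text{const}^{\#\text{blocks}}\,du'\prod_e\jmath(Z_e)\,dZ,\tag{2.2}$$
where $\jmath$ is the Haar density in exponential coordinates and $\jmath(0)=1$. Each $Z_e$ is the logarithm of the holonomy of a contractible loop within two blocks. So $|Z|_\infty+\|u'\|\le C_b\|u\|$ when $\|u\|$ is small.

Let $u^{(k)}$ be the $k$-th iterate of the block map. It lives on $V_k=(L/b^k)^3$ sites. Each of its plaquette and site variables depends only on a cube of side $2b^k$. Set
$$\mathcal G_k=\{\|u^{(j)}\|\le\delta_j\text{ for all }j\le k\}.$$

## 3 Estimates for the linearized problem

In this section we study the block map near $U=1$, $\chi=0$, on $\mathbb Z^3$. Write $U=e^A$. Up to a coarse gauge transformation the linearization is $Q_b$, where
$$(Q_\ell A)_\mu(y)=\ell^{-3}\sum_x\sum_{0\le j<\ell}A_\mu(x+j\hat\mu),\qquad (Q_\ell\chi)(y)=\ell^{-2}\sum_x\chi_x,$$
and $x$ runs over $\ell y+\{0,\dots,\ell-1\}^3$. We have $Q_\ell Q_{\ell'}=Q_{\ell\ell'}$, and $Q_\ell$ maps gradients onto gradients.

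For $\ell=b^k$ and square summable data, define
$$\mathcal Q_k(A',\chi')=\ell\,\min\big\{\tfrac12\|dA\|_2^2+\|\nabla\chi\|_2^2:\ Q_\ell(A,\chi)=(A',\chi')\big\}.$$

**Lemma 3.1.** *A minimizer exists, and $(dA,\chi)$ is unique. The following hold with constants independent of $b$ and $k$.*

*(i) Let $(A^j,\chi^j)=Q_{b^j}(A,\chi)$ and $s=b^{k-j}$. The kernels of $A'\mapsto dA^j$ and $\chi'\mapsto\nabla\chi^j$ are bounded by $C_qs^{-2}(1+|y-x/s|)^{-q}$ for all $q$. The kernel of $\chi'\mapsto\chi^j$ obeys this bound with $s^{-1}$ in place of $s^{-2}$. Gradients $A'$ give $dA^j=0$, and a constant $\chi'$ gives $\chi^j=\chi'/s$.*

*(ii) The blocks $y+\{0,1\}^3$ contribute at least $c(|dA'(y)|^2+|\nabla\chi'(y)|^2)$ to $\mathcal Q_k$.*

*(iii) At momentum $p$, the form $\mathcal Q_k$ equals $(1+O(|p|^2))(\frac12|dA'|^2+|\nabla\chi'|^2)$.*

*Proof.* The case $k=0$ is trivial, so let $\ell\ge2$. Fix $|p|_\infty<3\pi/2$, put $\xi_l=p+2\pi l$ for $l\in\mathbb Z^3\cap(-\ell/2,\ell/2]^3$, and consider $A(x)=\ell^{-1}\sum_lA(l)e^{i\xi_l\cdot x/\ell}$. Set
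$$\partial_\nu(\xi)=\ell(e^{i\xi_\nu/\ell}-1),\quad r_\nu(\xi)=\frac{e^{i\xi_\nu}-1}{\partial_\nu(\xi)},\quad q_0=r_1r_2r_3,\quad q=q_0\operatorname{diag}(r_\nu).$$
The constraint is $\sum_lq(\xi_l)A(l)=A'$, and the rescaled energy per block is $\frac12\sum_l|\partial(\xi_l)\wedge A(l)|^2$. Directly from the definitions, $|r_\nu(p)|\ge c$ and $|\partial(\xi_l)|\ge c|l|$. Moreover $r_\nu(\xi_l)$ and its $p$-derivatives are $O((1+|l_\nu|)^{-1})$.

A gauge transformation $A(l)\mapsto A(l)+\partial(\xi_l)\Lambda(l)$ preserves the constraint if $\sum_l q_0(\xi_l)\Lambda(l)=0$. Since $q_0(p)\ne0$, the $\Lambda(l)$ with $l\neq0$ are free. We may therefore add $\frac12\sum_{l\ne0}|\overline{\partial(\xi_l)}\cdot A(l)|^2$ to the energy without changing the minimum or the optimal $dA$.

Put $W=\partial(p)\wedge q(p)^{-1}$ and eliminate $A(0)$. It remains to minimize
$$\sum_{l\ne0}|\partial(\xi_l)|^2|A(l)|^2+\Big|W\Big(A'-\sum_{l\ne0}q(\xi_l)A(l)\Big)\Big|^2 .$$
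With $\Sigma=\sum_{l\ne0}|\partial(\xi_l)|^{-2}q(\xi_l)q(\xi_l)^*\ge0$, the solution is
$$A(l)=|\partial(\xi_l)|^{-2}q(\xi_l)^*\,W^*(1+W\Sigma W^*)^{-1}WA',\qquad l\ne0 .$$
The minimum is $\langle WA',(1+W\Sigma W^*)^{-1}WA'\rangle$. This gives (iii), because $W=O(|p|)$ and $|r_\nu(p)|=1+O(|p|^2)$.

The series $\sum_{l\neq0}|l|^{-1}\prod_\nu(1+|l_\nu|)^{-1}$ converges. Hence $\ell^2dA(x)$ and all its $p$-derivatives are uniformly bounded for $x$ in the block at the origin. By uniqueness this function is periodic in $p$. Fourier inversion gives (i) for $j=0$.

The scalar problem is solved by the same formulas, with $q_0$ in place of $q$ and $W=\partial(p)/q_0(p)$. At $p=0$ its solution is constant.

Finally, $dA^j$ and $\nabla\chi^j$ are $b^{2j}$ times local averages of $dA$ and $\nabla\chi$, with weights at most $b^{-3j}$. Likewise $\chi^j$ is $b^j$ times an average of $\chi$. This proves (i) for all $j$, and Jensen's inequality gives (ii). ∎

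A minimizer for level $k$ is also a minimizer for its own level $j$ averages. Thus the maps in (i) compose.

In the linearized coordinates of Section 2.4, $Z$ is a finite range function of $dA$ and $\nabla\chi$. By (ii) and iterated minimization,
$$\mathcal Q_k(A',\chi',Z_*+\zeta)=\mathcal Q_k(A',\chi',Z_*)+\tfrac12\langle\zeta,M_k\zeta\rangle,\qquad M_k\ge c_b>0.\tag{3.1}$$
Here $Z_*$ is the $Z$-coordinate of the level $k$ average of the level $k+1$ minimizer.

Put $M^\theta=1-\theta+\theta M_k$ for $\theta\in[0,1]$. The symbols of $M^\theta$ and of its inverse are smooth, uniformly in $k$ and $\theta$. So their kernels decay faster than any power.

The linear map $Z_*$ annihilates gradients $A'$ and constants $\chi'$. We extend it to nonlinear fields covariantly: on the block $y$, we apply it to the axial variables $(a^y,w^y)$ of $u'$.

## 4 Speed of divergence for the expansion coefficients

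We now construct the effective actions as formal series and bound their coefficients.

### 4.1 The recursion

A *local series at $x$* is a formal power series in $\varepsilon,\tau$ and in field variables attached to sites and links. We require every coefficient kernel $\mathsf k$ to have finite seminorms
$$\sum|\mathsf k(i_1,\dots,i_j)|\,(1+\max_l|i_l-x|)^q,\qquad q\ge0 .$$
Fields have *order* one, and $\varepsilon,\tau$ have order two. Products and derivatives are continuous in these seminorms, order by order. So is the substitution of series without constant term whose seminorms grow polynomially in the position of the substituted variable.

A *density* is an invariant local series at $0$ in $(a,\chi,w,\varepsilon,\tau)$ without field independent terms. Its *tree part* is its value at $\varepsilon=\tau=0$. Let $I$ be the ideal generated by $a$ and $w$.

The initial density $s_0$ is the Taylor series of the contribution of one site to $\mathcal S$, with $r$ replaced by $\tau+m_{1,0}\varepsilon+m_{2,0}\varepsilon^2$. Given $s_k$, express the fine field through $U'=e^{A'}$, $\chi'$ and $Z=Z_*+\zeta$. Set
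$$\Phi_y=\sum_{x\in B_y}s_k(a^x,\chi_x,w^x)-\varepsilon\sum_{e\text{ starting in }B_y}\log\jmath(Z_e),\qquad\Phi=\sum_y\Phi_y .$$
Then $\Phi_y$ is a local series at $y$. The derivative $\partial_i\Phi=\partial\Phi/\partial\zeta_i$ is a local series at $i$. We have
$$\Psi:=\Phi-\Phi|_{\zeta=0}=\sum_y\psi_y,\qquad\psi_y=\zeta_y\cdot\int_0^1\nabla_{\zeta_y}\Phi(s\zeta)\,ds .$$

Put $\Psi^\theta=\frac{1-\theta}2|\zeta|^2+\theta\Psi$. We will see inductively that the quadratic part of $s_k$ is the contribution of one block to $\mathcal Q_k$. By (3.1), $\nabla\Psi^\theta-M^\theta\zeta$ then has order at least two.

For a local series $F$ define
$$X(F)=(M^\theta)^{-1}\int_0^1\nabla F(s\zeta)\,ds,\qquad\mathcal KF=\varepsilon\operatorname{div}X(F)-X(F)\cdot(\nabla\Psi^\theta-M^\theta\zeta).$$
The first term of $\mathcal K$ preserves the order and lowers the degree in $\zeta$. The second raises the order. So $\langle F\rangle_\theta=\sum_{j\ge0}(\mathcal K^jF)|_{\zeta=0}$ is a finite sum in each order. Since $F-F|_{\zeta=0}=X(F)\cdot M^\theta\zeta$, telescoping gives
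$$F-\langle F\rangle_\theta=X\cdot\nabla\Psi^\theta-\varepsilon\operatorname{div}X,\qquad X=\sum_jX(\mathcal K^jF).\tag{4.1}$$

Restrict to the coarse axial gauge at $0$, that is, $A'=a$ and $\chi'_y=\chi+w_y$. Define a series $e_k$ and a density $\tilde s_{k+1}$ by
$$\Phi_0|_{\zeta=0}+\int_0^1\big\langle\psi_0-\tfrac12|\zeta_0|^2\big\rangle_\theta\,d\theta=\varepsilon\,e_k(\varepsilon,\tau)+b^{-1}\tilde s_{k+1}(a,\chi,w,b\varepsilon,b^2\tau).\tag{4.2}$$
Field independent terms arise only through $\varepsilon\operatorname{div}$, which explains the factor $\varepsilon$.

For $j\le k$ and $s=b^{k-j}$, define a linear map on densities by
$$\mathcal T_{j,k}F=s\sum_{x\in\{0,\dots,s-1\}^3}F(a^x,\chi_x,w^x,\varepsilon/s,\tau/s^2).$$
The arguments are the linearized axial variables of the field $(A^j,\chi^j)$ of Lemma 3.1, with data $(a,\chi+w)$. These maps compose and preserve $I$ and $I^2$.

Give $\chi$ and $\varepsilon$ *dimension* one, and $a,w,\tau$ dimension two. By Lemma 3.1(i), for a component $F$ of dimension $\mathsf d$,
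$$\text{each seminorm of }\mathcal T_{j,k}F\ \le\ Cb^{(4-\mathsf d)(k-j)}\times\text{a seminorm of }F.\tag{4.3}$$
Write $\tilde s_{k+1}=\mathcal T_{k,k+1}s_k+\mathcal N_{k+1}$.

**Lemma 4.1.** *(i) The source $\mathcal N_{k+1}$ has order at least three. Its component of order $\omega$ and field degree $i$ is a continuous polynomial function, uniformly in $k$, of the components of $s_k$ that have order less than $\omega$, or order $\omega$ and field degree larger than $i$. Tree components depend only on tree components of lower order.*

*(ii) If the tree part of $s_k$ lies in $I^2$, so does that of $\tilde s_{k+1}$.*

*Proof.* (i) In $\Phi_0|_{\zeta=0}$, the linear part of the substitution gives $\mathcal T_{k,k+1}s_k$, and its nonlinear part raises the order. The order two part of $\psi_0$ is quadratic in $\zeta$, so it contributes only to $e_k$.

A component of $s_k$ of order $\omega\ge3$ can enter the integral in (4.2) at order $\omega$ in two ways. It can enter through $\psi_0$, or through $\nabla\Psi^\theta$ multiplied by the linear part of $X$. Both expressions vanish at $\zeta=0$. They therefore contribute only after an application of $\varepsilon\operatorname{div}$, which lowers the field degree by two. All other terms involve lower orders only.

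(ii) Let $I'$ be generated by the coarse variables $a,w$ and by $\zeta$. When these vanish, the fine field is flat and covariantly constant. So the fine variables $a^x,w^x$ lie in $I'$. At tree level it follows that $\Phi_0,\psi_0\in I'^2$ and $\nabla\Psi^\theta\in I'$. Also $X(F)\in I'$ for $F\in I'^2$. Hence $\mathcal K$ preserves $I'^2$ at tree level. ∎

### 4.2 Mass renormalization

Define $P_k$ by $\mathcal T_{0,k}(\tau|\chi|^2)=\tau P_k$. Its seminorms are bounded, and $P_k-|\chi|^2\in I$.

For $j=1,2$, consider the part of $\mathcal N_{k+1}$ that is $\varepsilon^j$ times a quadratic form in $(\chi,w)$. By invariance it equals
$$\varepsilon^j\Big(n_{j,k}P_{k+1}+\sum_yc_y\langle\chi,w_y\rangle+\text{a quadratic form in }w\Big).$$
We obtain $s_{k+1}$ from $\tilde s_{k+1}$ by replacing $\langle\chi,w_y\rangle$ with $-\frac12|w_y|^2$ in these two terms. This does not change the sum over a torus, because
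$$\langle\chi_x,w^x_{y}\rangle+\tfrac12|w^x_{y}|^2=\tfrac12(|\chi_y|^2-|\chi_x|^2).$$

**Theorem 4.2.** *The numbers $m_{1,0},m_{2,0}$ can be chosen so that the following hold for $k\le K$, up to order $n$.*

*(i) All seminorms of $s_k$, and all coefficients of $e_k$, are at most $C(1+K-k)^C$.*

*(ii) The tree part of $s_k$ is $s_k^0+\kappa s_k^1$, where both terms obey (i). Here $s_k^0\in I^2$ does not depend on $\kappa$, and its quadratic part is the contribution of one block to $\mathcal Q_k$. The series $s_k^1$ has order at least four, and its order four part is $|\chi|^4$ modulo $I$.*

*(iii) The coefficient of $|\chi|^2$ in $s_K$ is $\tau+O(\varepsilon^2+\tau^2)$.*

*Proof.* By Lemma 4.1, the quadratic tree part is transported by $\mathcal T$, and the tree part at $\kappa=0$ stays in $I^2$. Tree sources of orders three and four do not depend on $\kappa$. They therefore lie in $I^2$ and have dimension at least five. Tree sources of higher order have dimension at least five automatically.

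Every term has field degree at least two. So the only other types of dimension at most four are
$$\tau\chi^2,\qquad\varepsilon\chi^2,\qquad\varepsilon\chi w,\qquad\varepsilon^2\chi^2.$$
The first has no source, by Lemma 4.1(i). The others have been reduced to multiples of $P_k$ and terms of dimension at least five. Consequently
$$s_k=\mathcal T_{0,k}\big(s_0^{(2)}+\kappa|\chi|^4\big)+(\tau+m_{1,k}\varepsilon+m_{2,k}\varepsilon^2)P_k+\sum_{j\le k}\mathcal T_{j,k}\mathcal N'_j .$$
Here $s_0^{(2)}$ is the quadratic tree part of $s_0$, and $\mathcal N_0'$ consists of the higher terms of the plaquette action. Every $\mathcal N_j'$ has dimension at least five, and
$$m_{1,k+1}=b\,m_{1,k}+n_{1,k},\qquad m_{2,k+1}=m_{2,k}+n_{2,k}.$$

We argue by induction on increasing order and, within one order, on decreasing field degree. At each stage, the sources at level $j$ are already determined and bounded by $C(1+K-j)^C$. By (4.3), their contribution to $s_k$ is at most
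$$C\sum_{j\le k}b^{j-k}(1+K-j)^C\le C(1+K-k)^C.$$
When the induction reaches $\varepsilon\chi^2$ and $\varepsilon^2\chi^2$, we impose $m_{1,K}=0$ and $m_{2,K}=0$. Then
$$m_{1,k}=-\sum_{k\le j<K}b^{k-j-1}n_{1,j},\qquad m_{2,k}=-\sum_{k\le j<K}n_{2,j}$$
obey the same bound. This proves (i) and (iii).

The tree components are polynomials in $\kappa$ of bounded degree, and the bounds hold for all $\kappa\in[0,1]$. Together with the formula for $s_k$, this gives (ii). ∎

We set $r_*=m_{1,0}g^2+m_{2,0}g^4$. The numbers $n_{1,j}$ depend only on tree components, whose bounds have no factor $1+K-j$. With (2.1), this gives $|r|\le Cg^2$.

### 4.3 Coercivity

Truncate $s_k$ at order $n$, keep only the variables within distance $R_k$, and set $(\varepsilon,\tau)=(\varepsilon_k,\tau_k)$. Summing over the sites of a torus defines a gauge invariant function $S_k(u)$ for $\|u\|\le C\delta_k$. Define $S_k^0$ from $s_k^0$ in the same way.

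Write $\rho_x=|\chi_x|$. Let $o_x$ be the largest value of $|U_\square-1|$ and $|D_e\chi|$ within distance $3R_k$ of $x$.

**Lemma 4.3.** *If $\|u\|\le C\delta_k$, then*
$$S_k^0\ge c\,\mathcal E(u),\qquad S_k\ge c\,\mathcal E(u)+\frac\kappa2\sum_x\rho_x^4-\varepsilon_kV_k.\tag{4.4}$$
*For $k=K$, dropping the index, the contribution of $x$ to $(S_K-S_K^0)/\varepsilon$ is*
$$m\rho_x^2+\rho_x^4/h+O\big(\rho_x^5/h+\rho_x^4+\varepsilon+R^Co_x/h\big).\tag{4.5}$$

*Proof.* We drop the index $k$. Within the range, $|a^x|+|w^x|\le CRo_x$. Also $\sum_xo_x^2\le R^C\mathcal E(u)$. Since $s^0\in I^2$, it equals its nonnegative quadratic part up to $O(R^C\delta o_x^2)$.

After a rotation, the axial variables at a neighbour of $x$ agree with the linear change of base point of those at $x$, up to $O(R^C\delta o_x)$. By Lemma 3.1(ii), the densities at $x+\{0,1\}^3$ therefore add up to at least $c$ times the contribution of $x$ to $\mathcal E$, minus $O(R^C\delta o_x^2)$. Summing over $x$ gives the first bound.

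By Theorem 4.2(ii), $\kappa s^1=\kappa\rho_x^4+O(R^C\delta(o_x^2+\kappa\rho_x^4))$. The terms containing $\varepsilon$ or $\tau$ are $O(R^C\delta^2\varepsilon)$. This proves the second bound.

For (4.5), use $\kappa=\varepsilon/h$, bound all terms in $I$ by $R^Co_x$, and apply Theorem 4.2 to the terms that depend on $\chi$ alone. ∎

## 5 Higher order expansion of the fluctuation integral

We next show that the recursion describes the true block transformation.

**Theorem 5.1.** *Let $k<K$ and $L/b^{k+1}\ge20R_k$. The image of $1_{\{\|u\|\le\delta_k\}}e^{-S_k/\varepsilon_k}du$ under the block map has density*
$$\mathsf p(u')\exp\Big(-S_{k+1}(u')/\varepsilon_{k+1}+V_{k+1}\big(c_k-e_k(\varepsilon_k,\tau_k)+O(h_k^{10})\big)\Big).$$
*Here $e_k$ is truncated as above, and $c_k$ depends only on $\varepsilon_k$, $b$ and $G$. Moreover:*

- *$0\le\mathsf p\le1$;*
- *$\mathsf p=0$ unless $\|u'\|\le C_b\delta_k$;*
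- *$\mathsf p\ge\exp(-V_{k+1}h_k^{10})$ if $\|u'\|\le\delta_{k+1}$.*

*Proof.* Drop the index $k$ and fix $u'$ with $\|u'\|\le C_b\delta$. Define $\Phi,\Psi,\psi_y$ as actual functions, using $S_k$ and the map $Z_*$ truncated at range $R$. Choose $C_1$ so that $\|u\|\le\delta$ implies $|\zeta|_\infty:=\max_y|\zeta_y|\le C_1\delta$.

**Step 1. Taylor expansion.** Fix $y$, and pass to the coarse axial gauge near $y$. This rotates each $\zeta_{y'}$ orthogonally. Consider $\Phi_y$, $\psi_y$, and $\partial_i\Phi$ for $|i-y|\le R$, on the set $|\zeta|_\infty\le2C_1\delta$.

These functions depend on variables within distance $5R$ of $y$, all of size at most $R^C\delta$. Their derivatives up to order $n+2$ are bounded by $R^C$. By Theorem 4.2 and (2.1), truncating the range changes Taylor coefficients by $O(h^\infty)$.

Hence (4.1) and (4.2), with $X$ and $\langle\cdot\rangle_\theta$ truncated in order and range, hold for the actual functions with error
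$$O(R^C\delta^{n+1})=O(\varepsilon h^{11}).\tag{5.1}$$

**Step 2. The cutoff.** Let $\mathsf M$ be the Hessian of $\Psi$ at $\zeta=0$, and put $\mathsf V=\Psi-\frac12\langle\zeta,\mathsf M\zeta\rangle$. By (3.1) and Step 1, $|\nabla\mathsf V|_\infty\le R^C\delta^2$ on $|\zeta|_\infty\le2C_1\delta$.

Let $\pi$ be a smooth radial cutoff on each $\zeta_y$. It equals the identity up to radius $C_1\delta$, has values of size at most $2C_1\delta$, and has bounded derivative. On the whole space define
$$\tilde\Psi^\theta=\tfrac12\langle\zeta,\mathsf M^\theta\zeta\rangle+\theta\,\mathsf V(\pi\zeta),\qquad\mathsf M^\theta=1-\theta+\theta\mathsf M.$$

In the axial gauge at $y$, the entries of $\mathsf M$ near $y$ agree with those of $M_k$ up to $O(R^C\delta)$. Build a matrix $\mathsf C$ whose columns at $y$ are, in that gauge, the columns of $(M^\theta)^{-1}$ truncated at range $R$. Then, in operator norm on $\ell^\infty$, we have $\|\mathsf C\|\le C$ and $\mathsf M^\theta\mathsf C=1+O(R^C\delta)$. Hence
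$$\|(\mathsf M^\theta)^{-1}\|_{\infty\to\infty}\le C .$$
The matrices $\mathsf M^\theta$ are symmetric and invertible for all $\theta$, and $\mathsf M^0=1$. So they are positive definite.

**Step 3. The supremum estimate.** The probability measure $\mathbb Q^\theta\propto e^{-\tilde\Psi^\theta/\varepsilon}$ is stationary for
$$d\zeta=-\zeta\,ds-\theta(\mathsf M^\theta)^{-1}\nabla(\mathsf V\circ\pi)(\zeta)\,ds+\sqrt{2\varepsilon}\,(\mathsf M^\theta)^{-1/2}dW_s .$$
Write the stationary solution in mild form. It is a centred Gaussian vector with covariance $\varepsilon(\mathsf M^\theta)^{-1}$, plus a vector of supremum norm at most $R^C\delta^2=o(\delta)$.

Since $\delta^2/\varepsilon\ge h^{-3/5}$, for every fixed $c>0$ we obtain
$$\mathbb Q^\theta(|\zeta_y|>c\delta)=O(h^\infty),\qquad\mathbb Q^\theta(|\zeta|_\infty\le c\delta)\ge e^{-V_{k+1}O(h^\infty)}.\tag{5.2}$$
The second bound uses Šidák's inequality [Si]: $\mathbb P(\max_i|\xi_i|\le s)\ge\prod_i\mathbb P(|\xi_i|\le s)$ for every centred Gaussian vector $\xi$. All moments of each $\zeta_y$ are bounded as well.

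**Step 4. The expansion.** We have
$$-\varepsilon\frac d{d\theta}\log\int e^{-\tilde\Psi^\theta/\varepsilon}d\zeta=\mathbb Q^\theta\big[\tilde\Psi^1-\tfrac12|\zeta|^2\big].$$
The integrand is a sum over $y$ of local functions of polynomial growth. The $y$-th equals $\psi_y-\frac12|\zeta_y|^2$ if the cutoff is inactive within distance $5R$ of $y$. By (5.2), the complementary event contributes $O(h^\infty)$.

For the truncated polynomial vector field $X$, integration by parts gives
$$\mathbb Q^\theta[X\cdot\nabla\tilde\Psi^\theta-\varepsilon\operatorname{div}X]=0.$$
By (4.1) and (5.1), the $y$-th expectation is therefore $\langle\psi_y-\frac12|\zeta_y|^2\rangle_\theta+O(\varepsilon h^{11})$.

Integrate in $\theta$, and use (2.2) and (4.2). The integral at $\theta=0$ is a standard Gaussian integral and determines $c_k$. This yields the claimed density, with
$$\mathsf p(u')=\mathbb Q^1\big(|\zeta|_\infty\le C_1\delta,\ \|u\|\le\delta\big).$$

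**Step 5. The lower bound.** Let $\|u'\|\le\delta_{k+1}=b^{1/5}\delta$. Lemma 3.1(i), applied in a local axial gauge, gives
$$\|u\|\le C_*b^{-4/5}\delta+C_b|\zeta|_\infty+R^C\delta^2,$$
with $C_*$ independent of $b$. We fix $b$ so that $C_*b^{-4/5}\le1/2$. Then (5.2) bounds $\mathsf p$ from below. ∎

## 6 Exclusion of large fields

In this section we prove that the cutoffs hold with high probability in the full model. Set
$$E_k(t)=\sum_{j<k}b^{-3(j+1)}\big(c_j-e_j(\varepsilon_j,\tau_j)\big).$$
Assume $L/b^k\ge h_k^{-1/50}$. We iterate Theorem 5.1, using $\sum_{j\le k}V_jh_j^{10}\le CV_kh_k^{10}$. For $k\geq1$ and any gauge invariant set $\mathcal A$, this gives
$$Z_L(\mathcal G_{k-1},\,u^{(k)}\in\mathcal A)\le e^{L^3E_k+CV_kh_k^{10}}\int_{\mathcal A\cap\{\|u\|\le C\delta_k\}}e^{-S_k/\varepsilon_k}du.\tag{6.1}$$
If $\mathcal A\subset\{\|u\|\le\delta_k\}$, the reverse inequality holds with $-CV_kh_k^{10}$ in the exponent. For such $\mathcal A$ both inequalities also hold for $k=0$, by Taylor's formula.

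Use (4.4) for an upper bound. For a lower bound, restrict to $|U_e-1|,|\chi_x|\le\varepsilon_k$. We get
$$Z_L(\mathcal G_k)\le e^{L^3E_k+CV_k},\qquad Z_L\ge e^{L^3E_k-CV_k\log(1/\varepsilon_k)}.\tag{6.2}$$
The second inequality holds for arbitrarily large $L$, so it also bounds $f$.

Let $D_k$ be the smallest power of two that is at least $\varepsilon_k^{-1/20}$.

**Theorem 6.1.** *Let $k\le K$.*

*(i) If $h_k^{-1/50}\le L/b^k\le2D_k$, then $\mathbb P_L(\mathcal G_k^c)\le\exp(-V_kh_k^{-1/200})$.*

*(ii) If $L/b^k\ge2D_k$, a given plaquette or site of $u^{(k)}$ violates the bound $\delta_k$ with probability at most $\exp(-D_k^3)$.*

*Proof.* We argue by induction on $k$, assuming (ii) on all lower levels. For (i), write $L_j=L/b^j$ and distinguish two kinds of levels $j\le k$.

**Step 1. Levels with $L_j\le\varepsilon_j^{-1/10}$.** Suppose $\|u^{(j)}\|>\delta_j$. One of the following occurs.

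- Some plaquette exceeds $\delta_j$. Then $\mathcal E\ge\delta_j^2/2$.
- The modulus $|\chi|$ takes values above $\delta_j$ and below $\delta_j/2$. Summing along a path gives $\mathcal E\ge c\delta_j^2/L_j$.
- We have $|\chi|\ge\delta_j/2$ everywhere. Then $\kappa\sum|\chi|^4\ge c\varepsilon_jV_jh_j^{-1/5}$.

Since $\varepsilon_j\le h_j$, we have $\delta_j^2/L_j\ge\varepsilon_jV_jh_j^{-1/5}$. In all three cases, (4.4), (6.1) and (6.2) give
$$\mathbb P_L(\mathcal G_{j-1}\setminus\mathcal G_j)\le\exp(-cV_jh_j^{-1/5}).$$
For $j=0$ we use the bare action in place of (6.1). It satisfies (4.4) for all fields, because $|r|\le C\varepsilon_0$. Half of its quartic term makes the integral over $\chi$ converge.

**Step 2. Levels with $L_j>\varepsilon_j^{-1/10}$.** Since $L_j\le4\varepsilon_k^{19/20}/\varepsilon_j$, we have $j<k$ and $\varepsilon_j\le C\varepsilon_k^{19/18}$. Statement (ii) applies on level $j$. A union bound shows that these levels contribute at most
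$$\sum_jC\varepsilon_j^{-3}\exp(-\varepsilon_j^{-3/20})\le\exp(-cV_k\varepsilon_k^{-1/120}).$$
Together with Step 1, this proves (i).

**Step 3. Transfer to larger tori.** Let $\ell=b^kD_k$. By (i), $Z_{2\ell}\le2Z_{2\ell}(\mathcal G_k)$. So (6.2) yields
$$\ell^3(f_{2\ell}-f)\le CD_k^3\log(1/\varepsilon_k).$$
After a translation, the event $\mathcal A$ in (ii) depends only on $[0,\ell]^3$. By (i),
$$\mathfrak z_{2\ell}(\mathcal A)\le\mathbb P_{2\ell}(\mathcal A)^{1/8}\le\exp(-D_k^3h_k^{-1/200}).$$
The chessboard estimate, Lemma 2.1 and (2.1) now give (ii). ∎

## 7 The effective potential

We now evaluate the last integral. Throughout this section $k=K$, and we drop the index.

Let $D_*$ be the power of two in $[h^{-4},2h^{-4})$, and let $D\in\{D_*,2D_*\}$. The exponents in $D^{O(1)}$ below are absolute constants. Since $\varepsilon\le(bh)^{1/\sigma}$, we can fix $\sigma$ so that $D\le D_K$ and $\varepsilon^{1/2}D^{O(1)}\le h^{10}$ in every occurrence.

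For $\rho\le\delta$, write $U=e^A$ and $\chi=\rho v+\eta$. Let $H_\rho(A,\eta)$ be the quadratic Taylor term of $S^0_K$. Since $s^0\in I^2$, there are no lower Taylor terms. Moreover $H_\rho$ is a finite range quadratic form in $dA$ and $\omega=\nabla\eta+\rho Av$. By (4.4) and Theorem 4.2,
$$cH^{\rm ref}_\rho\le H_\rho\le CH^{\rm ref}_\rho,\qquad H^{\rm ref}_\rho=\tfrac12\|dA\|_2^2+\|\omega\|_2^2.\tag{7.1}$$

In the box $\{0,\dots,D-1\}^3$, put $A=0$ on the tree formed by the paths $\Gamma_{0,x}$. Call the remaining variables *inner* if they are at distance at least $4R$ from the boundary. All others are *outer*. Let $H_\rho^{\rm in}$ be the restriction of $H_\rho$ to the inner variables. Summing along paths in (7.1) gives $H^{\rm in}_\rho\ge D^{-O(1)}$.

**Lemma 7.1.** *There is $\bar m$ with $|\bar m|\le C$, independent of $D$ and $t$, such that*
$$\frac1{2D^3}\log\frac{\det H^{\rm in}_\rho}{\det H^{\rm in}_0}=\bar m\rho^2-c_G\rho^3+O\big((\rho^4+R/D)\log D\big).$$

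*Proof.* **Step 1. Periodic boundary conditions.** On the torus of side $D$, the transformations $(A,\eta)\mapsto(A-d\Lambda,\eta+\rho\Lambda v)$ preserve $H_\rho$. They map the tree gauge bijectively onto the gauge $d^*A=0$. This map and its inverse have norm $D^{O(1)}$. It is triangular in $(A,\eta)$, so its Jacobian does not depend on $\rho$.

In the gauge $d^*A=0$, replace the zero momentum block of $H_\rho$ by the identity. This is a change of bounded rank, and by (7.1) the resulting form has spectrum in $[D^{-O(1)},C]$.

The inner variables have codimension $O(D^2R)$. By interlacing of eigenvalues, we may replace $\det H_\rho^{\rm in}$ with $\prod_{p\ne0}\det H_\rho(p)$. The error in the logarithm of the ratio is $O(D^2R\log D)$. Here $H_\rho(p)$ is the symbol on transverse $A$ and arbitrary $\eta$.

**Step 2. The symbol.** As a form in $(dA,\omega)$, the symbol is polynomial in $\rho$ and smooth in $p$, with uniform bounds. At $\rho=0$ it has no mixed term, by evenness in the scalar variables.

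Lemma 3.1(iii) identifies its gauge part. Its scalar part at $p=0$ is a real symmetric $3\times3$ matrix acting on the direction index of $\omega$. By Lemma 3.1(iii), this matrix is the identity up to the truncation error. Therefore
$$H_\rho(p)-H^{\rm ref}_\rho(p)=O(|p|+|\rho|+h^\infty)\,(|dA|^2+|\omega|^2).\tag{7.2}$$
The term $h^\infty$ can be dropped, since $|p|\ge2\pi/D$.

Let $l(p,\rho)$ be the logarithm of $\det H_\rho(p)/\det H_0(p)$, minus the same quantity for $H^{\rm ref}$. It is even in $\rho$. For $|p|\le C\rho$, (7.1) and (7.2) give $l=O(\rho)$.

For complex $|\rho|\le c|p|$, both symbols divided by $|p|^2$ are uniformly invertible and differ by $O(|p|)$. So $l$ is analytic and $O(|p|)$ on this disc. Cauchy's estimate gives, on half the disc,
$$l(p,\rho)=l_2(p)\rho^2+O(\rho^4|p|^{-3}),\qquad|l_2(p)|\le C/|p| .$$
Summing over $p\neq0$ yields
$$D^{-3}\sum_pl=\rho^2D^{-3}\sum_pl_2+O(\rho^4\log D).$$
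For all $p\ne0$, differentiation gives $|l_2|\le C|p|^{-2}$ and $|\nabla l_2|\le C|p|^{-3}$. So the Riemann sum of $l_2$ equals its integral up to $O(D^{-1}\log D)$.

**Step 3. The reference form.** Put $\hat p^2=\sum_\mu|e^{ip_\mu}-1|^2$. For transverse $A$,
$$H^{\rm ref}_\rho(p)=\tfrac12\hat p^2|A|^2+\rho^2|Av|^2+\hat p^2|\eta|^2.$$
There are two polarizations, so the determinant ratio is $\prod_i(1+2\beta_i\rho^2/\hat p^2)^2$. Finally,
$$\int_{[-\pi,\pi]^3}\log\Big(1+\frac{M^2}{\hat p^2}\Big)\frac{dp}{(2\pi)^3}=M^2\int_{[-\pi,\pi]^3}\frac{dp}{(2\pi)^3\hat p^2}-\frac{M^3}{6\pi}+O(M^4),$$
and the corresponding Riemann sum has error $O(D^{-1}\log D)$. Taking $M^2=2\beta_i\rho^2$ completes the proof. ∎

The bound on $\bar m$ involves only $s_K^0$, so we may choose $C_0>|\bar m|+1$. Define
$$\mathcal W(\rho)=(m+\bar m)\rho^2-c_G\rho^3+\rho^4/h,\qquad\operatorname{err}(\rho)=o(1)(h^3+\rho^4/h).$$

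**Theorem 7.2.** *There is a number $c_D=O(\log(1/\varepsilon))$, independent of $t$, with the following properties.*

*(i) On the torus of side $D$, for $J\subset[0,\delta]$,*
$$\int_{\|u\|\le\delta,\ |\chi_0|\in J}e^{-S_K/\varepsilon}du\le\sup_{\rho\in J}e^{D^3(c_D-\mathcal W(\rho)+\operatorname{err}(\rho))}+e^{-cD^4}.$$

*(ii) On every torus of side at least $D$, for $\rho\le\delta/2$,*
$$\int_{\|u\|\le\delta}e^{-S_K/\varepsilon}du\ge e^{V_K(c_D-\mathcal W(\rho)-\operatorname{err}(\rho))}.$$

*Proof.* Let $e^{D^3c_D}$ be the integral of $e^{-H^{\rm in}_0/\varepsilon}$ over the inner variables. On links we normalize Lebesgue measure to agree with Haar measure at the identity. Note that $(R/D)\log(1/\varepsilon)=o(h^3)$, so surface terms are negligible.

(i) By (4.4), the set $\mathcal E>\varepsilon D^4$ contributes at most $e^{-cD^4}$. On its complement, $o_x\le2\varepsilon^{1/2}D^2$. Fix the tree gauge and rotate $\chi_0$ to $\rho v$. Inside the box we then have $|A|,|\eta|\le C\varepsilon^{1/2}D^3$. By (4.5),
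$$(S_K-S_K^0)/\varepsilon=D^3\big(m\rho^2+\rho^4/h+O(\operatorname{err}(\rho))\big).$$

Freeze the outer variables, including the links that close the torus. Densities that depend on an inner variable involve only the box. So, for inner variables of size at most $\varepsilon^{1/2}D^{O(1)}$, the function $S^0_K$ is a quadratic polynomial in them up to an error $O(\varepsilon^{3/2}D^{O(1)})$. The leading part of this polynomial is $H^{\rm in}_\rho$.

Its minimizer has size at most $\varepsilon^{1/2}D^{O(1)}$. There $S^0_K\ge0$ by (4.4), so the minimum of the polynomial is at least $-\varepsilon$. Hence the inner integral of $e^{-S^0_K/\varepsilon}$ is at most a constant times that of $e^{-H_\rho^{\rm in}/\varepsilon}$. The outer variables have total volume at most $e^{CD^2R}$. Lemma 7.1 gives (i).

(ii) Tile the torus by boxes of side $D$ and fix the tree gauge in each. Write $\chi=\rho v+\eta$. Restrict the outer variables, including the links between boxes, to size $\varepsilon$. This costs a factor $\varepsilon^{CD^2R}$ per box.

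Restrict the inner variables to size $\varepsilon^{1/2}D^{O(1)}$, with an exponent large enough to retain half of the Gaussian mass in each box. These fields satisfy $\|u\|\le\delta$. On them, $S_K^0/\varepsilon$ is the sum over boxes of $H^{\rm in}_\rho/\varepsilon$, up to $O(1)$ per box. Now apply (4.5) and Lemma 7.1. ∎

## 8 Proof of Theorem 1.1

**Step 1. Normalization.** By Theorem 4.2(i), the terms of $E_K$ that are nonlinear in $t$ are bounded by
$$C\sum_{j<K}b^{-3j}\tau_j^2(1+K-j)^C\le Cb^{-3K}\tau_K^2.$$
Thus $E_K(t)=E_K(0)-y_0t+O(b^{-3K}\varepsilon_K^2)$ for some number $y_0$.

Write $h=h_K$ and $V=V_K$. Parametrize $r$ by $\vartheta$ through $m+\bar m=h\vartheta$. Set
$$Y=\frac{\kappa^2}{g^2}\Big(L^{-3}\sum_x|\varphi_x|^2-y_0\Big),\qquad\hat Z_L(\vartheta)=Z_Le^{-L^3(E_K(0)-y_0t)}.$$
Then $\hat Z_L(\vartheta)$ is the integral of $e^{-Vh^3\vartheta Y}$ against a measure independent of $\vartheta$. Let
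$$\hat f(\vartheta)=\lim_L(Vh^3)^{-1}\log\hat Z_L(\vartheta).$$
It suffices to show that $\hat f'$ has a jump close to $Y_*:=c_G^2/4$, since $g^2Y_*/\kappa^2=c_G^2g^6/4\lambda^2$.

We have $\mathcal W(hz)=h^3\mathsf w_\vartheta(z)$, where
$$\mathsf w_\vartheta(z)=\vartheta z^2-c_Gz^3+z^4=z^2(z-c_G/2)^2+(\vartheta-Y_*)z^2 .$$
Let $|\vartheta-Y_*|\le2$ and $L=b^KD$, and put $z=|\chi^{(K)}_0|/h$. For each fixed nonempty set $J$, (6.1), its reverse and Theorem 7.2 give
$$\hat Z_L(\vartheta;\mathcal G_K,z\in J)\le\exp\Big(Vh^3\big(\hat f(\vartheta)+\min\mathsf w_\vartheta-\inf_J\mathsf w_\vartheta+o(1)\big)\Big).\tag{8.1}$$
By Theorem 6.1, $\mathbb P_L(\mathcal G_K^c)\le e^{-V}$. Together with $f_L\ge f$, the same estimates yield
$$L^3(f_L-f)=o(Vh^3),\qquad\hat f(\vartheta)=c_Dh^{-3}-\min\mathsf w_\vartheta+o(1).\tag{8.2}$$

**Step 2. A forbidden range on small tori.** Fix $\gamma_1\in(0,Y_*/20)$, and put $Y_0=0$ and $Y_1=Y_*$. Let
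$$J_i=\{z:|z^2-Y_i|\le\gamma_1/4\},\qquad i=0,1.$$
Choose $\gamma_2\in(0,1)$ so that $\mathsf w_\vartheta\ge c>0$ outside $J_0\cup J_1$ whenever $|\vartheta-Y_*|\le\gamma_2$. From now on $\vartheta$ lies in this interval. Since $\min\mathsf w_\vartheta\le0$, (8.1) shows that the event $z\notin J_0\cup J_1$ has probability at most $e^{-cVh^3}$.

For $z\in J_i$ we use the exponential Chebyshev inequality:
$$\hat Z_L(\vartheta;\mathcal G_K,z\in J_i,Y>Y_i+\gamma_1)\le e^{-Vh^3(Y_i+\gamma_1)}\hat Z_L(\vartheta-1;\mathcal G_K,z\in J_i).$$
We have $\inf_{J_i}\mathsf w_{\vartheta-1}\ge\min\mathsf w_\vartheta-Y_i-\gamma_1/4$. By (8.1) and (8.2), the right side is at most
$$\exp\big(Vh^3(\hat f(\vartheta)-\tfrac34\gamma_1+o(1))\big).$$
The event $Y<Y_i-\gamma_1$ is treated in the same way with $\vartheta+1$. Consequently, for both values of $D$,
$$\mathbb P_L\big(\operatorname{dist}(Y,\{0,Y_*\})>\gamma_1\big)\le e^{-cVh^3},\qquad Vh^3\ge h^{-9}.\tag{8.3}$$

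**Step 3. Transfer to infinite volume.** Let $\ell=b^KD_*/2$, and now let $L$ be large. For a closed cube $B$ of side $\ell$ or $2\ell$, define $Y_B$ as the average corresponding to $Y$. A site receives a factor $\frac12$ for each face containing it. Then $Y_B$ is reflection symmetric, and $Y$ is the mean of the $Y_B$ over a tiling.

The forbidden set in (8.3) consists of three intervals. If all $Y_B$ in a tiling lie in one of them, so does $Y$. By (8.2), (8.3) and Lemma 2.1, each of the three events for $Y_B$ therefore satisfies
$$\mathfrak z_L\le\mathfrak z:=\exp(-ch^{-9}).$$

Say that $B$ has *type* $i$ if $|Y_B-Y_i|\le\gamma_1$. Consider the cubes of side $2\ell$ with corners in $\ell\mathbb Z^3$. Call one *regular* if it and its eight subcubes all have a type. These types must agree. Otherwise its average would be within $\gamma_1$ of $jY_*/8$ for some $1\le j\le7$, which is forbidden. Hence overlapping regular cubes have the same type.

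Among any $j$ such cubes, at least $j/8$ belong to one tiling. Each irregular cube is irregular for one of $27$ reasons. The chessboard estimate, applied to the more frequent of the two cube sizes, shows that all $j$ are irregular with probability at most $(27\,\mathfrak z^{1/16})^j$.

We now apply the Peierls argument. Suppose two regular cubes have different types. Then either one of them is surrounded by a $*$-connected set of irregular cubes, or there is such a set with diameter comparable to that of the torus. The number of $*$-connected sets of size $j$ surrounding a given point is at most $C^j$. So, uniformly in large $L$ and in the cubes $B,B'$ of side $\ell$,
$$\mathbb P_L(B\text{ has no type})=o(1),\qquad\mathbb P_L(B\text{ has type }0,\ B'\text{ has type }1)=o(1).\tag{8.4}$$

**Step 4. The jump.** Let $V_B=(\ell/b^K)^3$. The chessboard estimate and (8.2) give
$$\limsup_L\mathbb E_Le^{\pm V_Bh^3Y_B}\le e^{V_Bh^3(\hat f(\vartheta\mp1)-\hat f(\vartheta))}\le e^{CV_Bh^3}.$$
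Hence $\mathbb E_LY_B^2\le C$ for large $L$. By the Cauchy–Schwarz inequality, cubes without a type contribute $o(1)$ to $Y$ in $L^1$.

By (8.4), the product of the fractions of cubes of types $0$ and $1$ has expectation $o(1)$. Thus, with probability $1-o(1)$, $Y$ is within $2\gamma_1$ of $\{0,Y_*\}$.

If $\hat f$ is differentiable at $\vartheta$, then $Y\to-\hat f'(\vartheta)$ in probability as $L\to\infty$, by the exponential Chebyshev inequality. Therefore, at every such point in the interval,
$$\operatorname{dist}\big(-\hat f'(\vartheta),\{0,Y_*\}\big)\le2\gamma_1 .$$

Finally, (8.2) gives
$$\hat f(Y_*-\gamma_2)-\hat f(Y_*)\ge\gamma_2Y_*-o(1),\qquad\hat f(Y_*)-\hat f(Y_*+\gamma_2)=o(1).$$
So both alternatives occur in the interval. Since $\hat f'$ is monotone, it jumps at some point by an amount between $Y_*-4\gamma_1$ and $Y_*+4\gamma_1$. Choosing $4\gamma_1\le\gamma Y_*$ completes the proof. ∎

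## 9 Applications

We evaluate the jump in the two models of Section 1.1. In both, $g^3\le\lambda$, and $o(1)$ tends to zero with $\lambda/g^2$, uniformly in the lattice spacing.

**Example 9.1 (Type I superconductors).** For $G=U(1)$ there is one eigenvalue, $\beta_1=1$, so $c_G=\sqrt2/3\pi$. The compact lattice Ginzburg–Landau model has a first order transition at which the density of $|\varphi|^2$ jumps by
$$(1+o(1))\,\frac{g^6}{18\pi^2\lambda^2}.$$
This is the value given by the cubic potential of [HLM].

**Example 9.2 (The electroweak transition).** For $G=SU(2)$ we have $\beta_1=\beta_2=\beta_3=\frac12$, so $c_G=1/2\pi$. In terms of the customary coupling $g_3^2=2g^2$, the $SU(2)$ Higgs model has a first order transition with jump
$$(1+o(1))\,\frac{g_3^6}{128\pi^2\lambda^2}.$$
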